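# Curves of genus three with bounded defect over every finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_q(3)$ be the maximal number of rational points on a curve of genus $3$ over $\mathbb F_q$. Serre asked whether $N_q(3)$ stays within a bounded distance of the Weil bound. We prove that it does: $N_q(3)\ge q+1+3\lfloor 2\sqrt q\rfloor-72$ for every prime power $q$. We also show that the Weil–Serre bound is attained for a positive proportion of primes $q$, and for every square $q$ of characteristic at least $7$. The proof constructs a one-parameter family of hyperelliptic curves of genus $3$ whose Jacobians are isogenous to the cube of a varying elliptic curve.

## 1. Introduction

Throughout, $q$ is a power of a prime $p$ and $m=\lfloor 2\sqrt q\rfloor$. Curves are smooth, projective and geometrically connected. The maximal number $N_q(g)$ of points on a curve of genus $g$ over $\mathbb F_q$ satisfies the Weil–Serre bound
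$$N_q(g)\le q+1+gm .$$
The difference between the two sides is called the *defect*. It is bounded independently of $q$ when $g\le2$. In his 1985 Harvard lectures Serre asked whether this persists in higher genus ([Se, §4.3]; see also [BHLR, §1]). We settle the case $g=3$.

Haloui [Ha], completing work of Xing, determined the characteristic polynomials of abelian threefolds over $\mathbb F_q$. The difficulty is to decide which of them come from curves, as was done in dimension $2$ in [HNR]. A geometrically indecomposable principally polarized threefold over $\mathbb F_q$ is either a Jacobian or the quadratic twist of one, and twisting reverses the sign of the trace. This is *Serre's obstruction*: a construction aimed at a curve with many points may produce a curve with few.

### Previous results

- Lauter, with an appendix by Serre [La2], proved that for every $q$ some genus $3$ curve has a number of points within $3$ of *either* $q+1+3m$ *or* $q+1-3m$. The proof does not say which.
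- The obstruction can be computed for an individual threefold from the modular form $\chi_{18}$ [LRZ]. This has produced optimal curves over particular fields; see the survey [Ri].
- Curves with many automorphisms give small defect in special characteristics. See Nart–Ritzenthaler [NR] for $p=2$, Auer–Top [AT] for $p=3$, and Mestre [Me] for $p=3,7$.
- Ibukiyama [Ib] proved that the defect is $0$ for $q=p^{2e}$ with $p$ and $e$ odd.
- For general $q$, Bergström, Howe, Lorenzo García and Ritzenthaler [BHLR] proved $N_q(3)>q+1+4\sqrt q-32$, and $N_q(3)\ge q+1+(6-\varepsilon)\sqrt q$ for $q>q_0(\varepsilon)$. They record as open even the existence of infinitely many primes with defect $0$ [BHLR, §2].

### New results

**Theorem 1.** *For every prime power $q$ there are curves $C^+$ and $C^-$ of genus $3$ over $\mathbb F_q$ with*
$$\#C^+(\mathbb F_q)\ge q+1+3m-72,\qquad \#C^-(\mathbb F_q)\le q+1-3m+72 .$$
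*If $q$ is prime, $72$ can be replaced by $36$. If $p\ge5$, the curves can be taken hyperelliptic.*

**Theorem 2.** *We have $N_q(3)=q+1+3m$, and this value is attained by a hyperelliptic curve,*

*(a) for a set of primes $q$ of lower density at least $1/8$;*

*(b) for every square $q$ with $p\ge7$.*

A maximal curve over $\mathbb F_{p^2}$ is superspecial, and by Ekedahl [Ek] there is no superspecial hyperelliptic curve of genus $3$ for $p\le5$. So part (b) has the following consequence.

**Corollary 3.** *A superspecial hyperelliptic curve of genus $3$ exists in characteristic $p$ if and only if $p\ge7$.*

To my knowledge, existence was previously known only under congruence conditions, such as $p\equiv3 \pmod 4$ [Oo], and by computation for bounded $p$.

Serre's obstruction vanishes on hyperelliptic Jacobians. Our results come from the following supply of them.

**Theorem 4.** *Let $k$ be a perfect field of characteristic different from $2$ and $3$. Let $E/k$ be an elliptic curve with $j(E)\ne0,1728$ and $E[2]\subset E(k)$. Let $\gamma$ be a Galois-equivariant endomorphism of $E[3]$ with $\gamma^2=-1$. Assume:*

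$(*)$ *there is no $\alpha\in\operatorname{End}(E_{\bar k})$ such that $\alpha^2+\alpha+2=0$ and $2\alpha+1=\pm\gamma$ on $E[3]$.*

*Then $E^3$ is isogenous over $k$ to the Jacobian of a geometrically hyperelliptic curve of genus $3$ over $k$.*

Condition $(*)$ is automatic if $j(E)\neq-3375$. Over a finite field, the hypotheses on $E[2]$ and $E[3]$ can be met by imposing a congruence modulo $12$ on the trace. This is why the defect is bounded.

To prove Theorem 4 we take the product of the three curves $2$-isogenous to $E$ and modify it at the prime $3$, in the manner of Kneser's neighbouring lattices (§2). An even theta constant of the resulting threefold is a sum of nine terms indexed by $E[3]$. With $\omega=e^{2\pi i/3}$, the sum is $4+4\omega+4\omega^2=0$ (§3). The threefold is indecomposable (§4), so it is a hyperelliptic Jacobian. Sections 5 and 6 deduce Theorems 1 and 2.

We do not determine $N_q(3)$ exactly for all $q$, and we make no claim that the constants in Theorem 1 are optimal.

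### Standard facts used

**(F1)** Over an algebraically closed field, an indecomposable principally polarized abelian threefold is the Jacobian of a curve of genus $3$ [OU].

**(F2)** The theta divisor of the Jacobian of a non-hyperelliptic curve of genus $3$ is smooth. This follows from the Riemann–Kempf singularity theorem [Ke].

**(F3)** If a principally polarized abelian variety over a perfect field $k$ becomes the Jacobian of a hyperelliptic curve over $\bar k$, then it is the Jacobian of a curve over $k$ (Serre's appendix to [La1]; see also [LRZ, Theorem 1.1.1]).

**(F4)** Let $t$ be an integer with $|t|<2\sqrt q$ and $p\nmid t$, and let $\pi$ be a root of $x^2+tx+q$. Every order of $\mathbb Q(\pi)$ containing $\pi$ is the endomorphism ring of an ordinary elliptic curve over $\mathbb F_q$ with Frobenius $\pi$ [Wa, Theorems 4.1 and 4.2]. Such a curve has $q+1+t$ points, and all its geometric endomorphisms are defined over $\mathbb F_q$.

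## 2. The threefold

Let $k$, $E$ and $\gamma$ be as in Theorem 4. The conditions on $j(E)$ and $(*)$ are not needed until §4. Since $x^2+1$ is irreducible over $\mathbb F_3$, the map $\gamma$ has trace $0$ and has no eigenvector.

Let $P_1,P_2,P_3$ be the points of order $2$ of $E$, and let $\varphi_i:E\to E_i=E/\langle P_i\rangle$ be the quotient maps. Put
$$A_0=E_1\times E_2\times E_3,$$
with its product principal polarization $\lambda_0$.

Let $T$ be the $3$-adic Tate module of $E$. Fix an isomorphism $\mathbb Z_3(1)\cong\mathbb Z_3$ and write $\langle\,,\rangle$ for the Weil pairing on $T$. The $\varphi_i$ identify the $3$-adic Tate module of $A_0$ with $M_0=T^3$. As $\deg\varphi_i=2$, the pairing attached to $\lambda_0$ is
$$\Omega(x,x')=2\sum_{i=1}^3\langle x_i,x_i'\rangle .$$
Write $s(x)=x_1+x_2+x_3$ and $\Delta(z)=(z,z,z)$. Define a lattice in $M_0\otimes\mathbb Q_3$ by
$$M=\Big\{x+\tfrac13\Delta(z)\ :\ x\in M_0,\ z\in T,\ \ 2s(x)\equiv(\gamma-1)z \pmod{3T}\Big\}.\tag{1}$$

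**Lemma 5.** *The lattice $M$ is Galois-stable and self-dual for $\Omega$, and $3M_0\subset M\subset\frac13M_0$.*

*Proof.* The inclusions are clear. Stability holds because $\gamma$ is Galois-equivariant.

For $a=x+\frac13\Delta(z)$ and $a'=x'+\frac13\Delta(z')$ in $M$,
$$\Omega(a,a')=\Omega(x,x')+\tfrac13\Big(\langle 2s(x),z'\rangle+\langle z,2s(x')\rangle+2\langle z,z'\rangle\Big).$$
Modulo $3$, the expression in large parentheses equals
$$\langle\gamma z,z'\rangle+\langle z,\gamma z'\rangle=\operatorname{tr}(\gamma)\langle z,z'\rangle=0 .$$
So $\Omega$ is integral on $M$.

The lattice $M\cap M_0=\{x\in M_0:s(x)\in3T\}$ has index $9$ in $M_0$. It also has index $9$ in $M$, being the kernel of the surjection $a\mapsto z\bmod 3T$. Thus $M$ has the same covolume as the self-dual lattice $M_0$, and is self-dual. ∎

It follows that $K=\frac13M/M_0$ is a Galois-stable maximal isotropic subgroup of $A_0[9]=\ker(9\lambda_0)$. Let
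$$\rho:A_0\to A=A_0/K$$
be the quotient. By descent of polarizations [Mu, §23], there is a unique principal polarization $\lambda$ on $A$ with $\rho^*\lambda=9\lambda_0$. The pair $(A,\lambda)$ is defined over $k$, and $A$ is $k$-isogenous to $E^3$.

The quasi-isogeny $\rho/3$ respects the polarizations and identifies the $3$-adic Tate module of $A$ with $M$. We use this identification from now on. Let $\rho':A\to A_0$ be the isogeny with $\rho'\rho=9$. Then $\rho'^*\lambda_0=9\lambda$, and on Tate modules $\rho'$ is the map $M\to M_0$, $a\mapsto3a$.

## 3. A vanishing theta constant

**Proposition 6.** *The theta divisor of $(A,\lambda)_{\bar k}$ is singular.*

*Proof.* In Steps 1–4 we take $k=\mathbb C$. We use canonical theta functions in the Appell–Humbert normalization [Mu, §§2–3].

**Step 1: notation.** Write $E=\mathbb C/L$. Let $h$ be the positive Hermitian form on $\mathbb C$ whose imaginary part $\langle\,,\rangle$ is unimodular on $L$. Then $E_i=\mathbb C/L_i$, where $L_1,L_2,L_3$ are the three lattices strictly between $L$ and $\frac12L$. Put
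$$\Lambda_0=L_1\oplus L_2\oplus L_3,\qquad H(v,v')=2\sum_i h(v_i,v_i'),\qquad\Omega=\operatorname{Im}H .$$
Then $(A_0,\lambda_0)=(\mathbb C^3/\Lambda_0,H)$. By (1), $(A,\lambda)\cong(\mathbb C^3/\Lambda,H)$, where
$$\Lambda=\Big\{x+\tfrac13\Delta(z)\ :\ x\in\Lambda_0,\ z\in L,\ \ 2s(x)\equiv(\gamma-1)z\pmod{3L}\Big\}.$$
Put $\Lambda_1=\Lambda\cap\Lambda_0$. The class of $z$ gives an isomorphism $\Lambda/\Lambda_1\cong L/3L$.

For $a\in\mathbb C^3$ define an operator on entire functions by
$$(S_af)(v)=\exp\!\big(-\pi H(v,a)-\tfrac\pi2H(a,a)\big)\,f(v+a).$$
A direct computation gives
$$S_aS_b=e^{-\pi i\,\Omega(a,b)}S_{a+b}.\tag{2}$$
A *semicharacter* of a lattice on which $\Omega$ is integral is a map $\chi$ to the unit circle with $\chi(a+b)=\chi(a)\chi(b)(-1)^{\Omega(a,b)}$. A *theta function* for $(H,\chi)$ is an entire function $f$ with $S_af=\chi(a)f$ for all $a$ in the lattice. When $\Omega$ is unimodular, the divisor of a nonzero theta function is a theta divisor. We use the same terminology in dimension one.

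**Step 2: a theta function on $A_0$.** Let $\vartheta_i$ be a theta function for the lattice $L_i$ and the form $2h$ whose zeros are the points of $\frac12L\setminus L_i$, all simple. Its divisor on $E_i$ is a single point of order $2$. So $\vartheta_i$ is even and its semicharacter takes values in $\{\pm1\}$. Hence
$$\theta_0(v)=\vartheta_1(v_1)\vartheta_2(v_2)\vartheta_3(v_3)$$
is an even theta function for $\Lambda_0$, with a semicharacter $\chi_0:\Lambda_0\to\{\pm1\}$.

Let $\sigma$ be the odd theta function for $L$ and $h$. It has simple zeros exactly on $L$, and its semicharacter takes values in $\{\pm1\}$. Compare the two functions
$$\theta_0(\Delta(u))\qquad\text{and}\qquad G(u)=\big(\sigma(2u)/\sigma(u)\big)^2 .$$
Both are theta functions for $L$ and $6h$. The first has semicharacter $\chi_0\circ\Delta$, and the second has trivial semicharacter. Each point of $\frac12L\setminus L$ lies in exactly one $L_i$, so both functions have double zeros on $\frac12L\setminus L$ and no other zeros.

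Their quotient is therefore entire with periodic absolute value, and so is constant. After rescaling $\theta_0$ we get
$$\theta_0(\Delta(u))=G(u),\qquad\chi_0(\Delta(z))=1\quad(z\in L).\tag{3}$$

Clearly $G(0)=4$. Now let $z\in L\setminus3L$ and $u=z/3$. Since $2u=-u+z$ and $\sigma$ is odd,
$$\sigma(2u)=\pm\exp\!\big(-\pi h(u,z)+\tfrac\pi2h(z,z)\big)\,\sigma(u)=\pm e^{\pi h(z,z)/6}\,\sigma(u).$$
So $G(u)=e^{\pi h(z,z)/3}$. For $c=\frac13\Delta(z)$ we also have $\frac12H(c,c)=\frac13h(z,z)$. Therefore
$$\theta_0(0)=4,\qquad\big(S_{\Delta(z)/3}\,\theta_0\big)(0)=1\quad(z\in L\setminus3L).\tag{4}$$

**Step 3: a theta function on $A$.** For $a\in\Lambda$ put $\chi(a)=\chi_0(3a)$. Because $9$ is odd, $\chi$ is a semicharacter of $\Lambda$. It takes values in $\{\pm1\}$ and agrees with $\chi_0$ on $\Lambda_1$.

By (2), the operators $U_a=\chi(a)S_a$ satisfy $U_aU_b=U_{a+b}$ for $a,b\in\Lambda$. Those with $a\in\Lambda_1$ fix $\theta_0$. Hence
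$$\theta=\sum_{a\in\Lambda/\Lambda_1}U_a\theta_0$$
is well defined, and is a theta function for $(H,\chi)$ on $\Lambda$. It is even, because $(U_a\theta_0)(-v)=(U_{-a}\theta_0)(v)$.

It is also nonzero. Indeed, by (2), $U_a\theta_0$ is an eigenfunction of each $S_b$ with $b\in\Lambda_0$, with eigenvalue $\chi_0(b)e^{-2\pi i\Omega(b,a)}$. Since $\Lambda_0$ is unimodular, the nine summands have distinct systems of eigenvalues. They are thus linearly independent.

**Step 4: the value at the origin.** Let $a=x+c\in\Lambda$, with $c=\frac13\Delta(z)$ as in the definition of $\Lambda$. Put
$$n=3\,\Omega(c,x)=\langle z,2s(x)\rangle\in\mathbb Z,\qquad\text{so that}\qquad n\equiv\langle z,\gamma z\rangle\pmod3 .$$
By (2) and (3),
$$S_a\theta_0=e^{\pi in/3}\chi_0(x)\,S_c\theta_0,\qquad\chi(a)=\chi_0\big(3x+\Delta(z)\big)=(-1)^{3n}\chi_0(x).$$
Multiplying these gives $U_a\theta_0=e^{10\pi in/3}S_c\theta_0=\omega^{-n}S_c\theta_0$. By (4),
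$$\theta(0)=4+\sum_{0\ne z\in L/3L}\omega^{-\langle z,\gamma z\rangle}.$$
Since $\gamma$ has no eigenvector, $\langle z,\gamma z\rangle$ is an anisotropic binary quadratic form over $\mathbb F_3$. Such a form takes each of the values $1$ and $-1$ four times. Thus
$$\theta(0)=4+4\omega+4\omega^2=0 .$$
As $\theta$ is even, its first derivatives also vanish at $0$. So its divisor is singular there.

**Step 5: other fields.** The case of characteristic $0$ follows by the Lefschetz principle.

In characteristic $p\ge5$, lift $E_{\bar k}$ to an elliptic curve over the ring $R$ of Witt vectors of $\bar k$. Torsion of order prime to $p$ is constant over $R$, so the $P_i$, $\gamma$ and $K$ lift. The construction of §2 then gives a principally polarized abelian scheme $\mathcal A/R$ with special fibre $(A,\lambda)_{\bar k}$.

After a finite extension of $R$, the generic fibre has a theta divisor, which is singular by the case of characteristic $0$. Its closure $\Theta\subset\mathcal A$ is a relative Cartier divisor whose special fibre is a theta divisor of $(A,\lambda)_{\bar k}$. The non-smooth locus of $\Theta\to\operatorname{Spec}R$ is closed and nonempty. By properness it meets the special fibre. ∎

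## 4. Indecomposability

**Proposition 7.** *If $j(E)\ne0,1728$ and $(*)$ holds, then $(A,\lambda)_{\bar k}$ is indecomposable.*

*Proof.* We work over $\bar k$, where $\operatorname{Aut}(E)=\{\pm1\}$. A hat denotes the dual of a homomorphism of elliptic curves.

A decomposable threefold has a principally polarized factor of dimension one. So suppose there are an elliptic curve $E'$ and a homomorphism $\psi:E'\to A$ with $\psi^*\lambda$ principal. Write $\rho'\psi=(\psi_1,\psi_2,\psi_3)$, and put $y_i=\hat\varphi_i\psi_i:E'\to E$. Since $\rho'^*\lambda_0=9\lambda$,
$$\sum\deg\psi_i=9,\qquad\sum\deg y_i=18 .$$

If $\psi$ sends an element of the $3$-adic Tate module of $E'$ to $x+\frac13\Delta(z)\in M$, then $y_i$ sends it to $6x_i+2z$. Hence
$$w=\frac{y_1+y_2+y_3}3,\quad u_1=\frac{y_2-y_3}3,\quad u_2=\frac{y_3-y_1}3,\quad u_3=\frac{y_1-y_2}3$$
are homomorphisms $E'\to E$. They satisfy $u_1+u_2+u_3=0$ and $w-y_1=u_2-u_3$. We record three further relations, each invariant under cyclic permutation of the indices.

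First, the degree is a quadratic form, so $3\sum\deg y_i=\deg(\sum y_i)+\sum_{i<j}\deg(y_i-y_j)$. This gives
$$\deg w+\deg u_1+\deg u_2+\deg u_3=6.\tag{5}$$

Second, on the element considered above, $w$ takes the value $2s(x)+2z\equiv(\gamma+1)z$ modulo $3$. So $w-y_1$ takes a value congruent to $(\gamma-1)z=\gamma(\gamma+1)z$. Hence
$$\gamma w=u_2-u_3\quad\text{on }E'[3].\tag{6}$$

Third, $\hat y_i=\hat\psi_i\varphi_i$ kills $P_i$, and $y_i\equiv w+u_i$ modulo $2\operatorname{Hom}(E',E)$. Hence
$$\hat w(P_i)=\hat u_i(P_i)\qquad(i=1,2,3).\tag{7}$$

We claim that $w\neq0$. If $w=0$, then by (6) every $y_i$ kills $E'[3]$, and so does every $\psi_i$. Each $\deg\psi_i$ is then divisible by $9$, so exactly one $\psi_i$ is nonzero. This contradicts $y_1+y_2+y_3=3w=0$.

Thus $1\le\deg w\le6$, so $w$ does not kill $E'[3]$. By (6), the $u_i$ are not all zero.

*Case 1: some $u_i$ is zero.* Say $u_1=0$, so that $u_3=-u_2\ne0$. By (7), $\hat w$ and $\hat u_2$ agree on $P_2$ and $P_3$, hence on $E[2]$, and both kill $P_1$. Their degrees are therefore even, and (5) forces $\deg w=\deg u_2=2$. Moreover
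$$\ker w=\hat w(E[2])=\hat u_2(E[2])=\ker u_2 .$$
So $u_2$ and $w$ differ by an automorphism of $E$, that is, $u_2=\pm w$. Now (6) gives $\gamma=\pm1$, which is false.

*Case 2: no $u_i$ is zero.* Since $\sum\deg u_i\le5$, one of them is an isomorphism, say $u_1$. Use it to identify $E'$ with $E$. Then
$$u_1=1,\qquad u_2+u_3=-1,\qquad\deg u_2+\deg u_3\le4 .$$
If one of $u_2,u_3$ had degree $1$, it would be $\pm1$, and the other would be $-2$ or $0$. Both are excluded. So $\deg u_2=\deg u_3=2$, and (5) gives $w=\pm1$.

From $\deg u_2=\deg(1+u_2)=2$ we see that $u_2$ has trace $-1$. Thus $u_2^2+u_2+2=0$, and (6) reads $\pm\gamma=2u_2+1$. This contradicts $(*)$. ∎

**Proof of Theorem 4.** By Proposition 7 and (F1), $(A,\lambda)_{\bar k}$ is the Jacobian of a curve of genus $3$. By Proposition 6 and (F2), that curve is hyperelliptic. By (F3), $(A,\lambda)$ is the Jacobian of a curve over $k$. Finally, $A$ is $k$-isogenous to $E^3$ by construction. ∎

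## 5. Finite fields of characteristic at least 5

Over a finite field every conic has a rational point, so a geometrically hyperelliptic curve is a double cover of $\mathbb P^1$. If such a curve has $q+1+r$ points, its quadratic twist has $q+1-r$ points.

**Proposition 8.** *Let $p\ge5$, and let $t$ be an integer with $|t|<2\sqrt q$ and $p\nmid t$. Suppose that*
$$t\equiv q+1\pmod4,\qquad t^2\equiv q-1\pmod3,\tag{8}$$
*and that $4q-t^2\notin\{16,28\}$. Then there is a hyperelliptic curve of genus $3$ over $\mathbb F_q$ whose Frobenius has characteristic polynomial $(x^2+tx+q)^3$. It has $q+1+3t$ points.*

*Proof.* Let $\pi$ be a root of $x^2+tx+q$. The element $(\pi-1)/2$ has trace $-(t+2)/2$ and norm $(q+1+t)/4$. Both are integers by (8). By (F4) there is an elliptic curve $E/\mathbb F_q$ with Frobenius $\pi$ and geometric endomorphism ring $\mathcal O=\mathbb Z[(\pi-1)/2]$. In particular $E[2]\subset E(\mathbb F_q)$.

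Since $t^2-4q\equiv-1\pmod3$, Frobenius generates a subfield $\mathbb F_9\subset\operatorname{End}(E[3])$. Let $\gamma$ be a square root of $-1$ in this field. It commutes with Frobenius.

The discriminant $(t^2-4q)/4$ of $\mathcal O$ is prime to $3$ and differs from $-4$ and $-7$. So $\mathcal O$ contains none of the maximal orders of discriminant $-3$, $-4$ or $-7$. Hence $j(E)\neq0,1728$ and $(*)$ holds. Apply Theorem 4. ∎

The solutions of (8) are as follows.

| $q \bmod 12$ | $1$ | $5$ | $7$ | $11$ |
|---|---|---|---|---|
| $t \bmod 12$ | $6$ | $2,\ 10$ | $0$ | $4,\ 8$ |

**Proof of Theorem 2(a).** For a prime $q\ge5$ we have $0<m<q$. Only $O(\sqrt X)$ primes $q\le X$ satisfy $4q-m^2\in\{16,28\}$. For every other prime $q\ge 5$, Proposition 8 applies with $t=m$ whenever $(q,m)\bmod12$ is one of the six pairs in the table.

It remains to show that, as $q$ runs over the primes, $(q,m)\bmod12$ is equidistributed among the $48$ pairs $(a,b)$ with $\gcd(a,12)=1$. We use the prime number theorem for progressions in almost all short intervals (see for instance [Ko]). With $Y=X^{2/5}$, it gives
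$$\int_X^{2X}\Big|\sum_{\substack{x<\ell\le x+Y,\ \ell\text{ prime}\\ \ell\equiv a\ (12)}}\log\ell-\frac Y4\Big|\,dx=o(XY).$$
The set $B=\{x\in[X,2X]:\lfloor2\sqrt x\rfloor\equiv b\pmod{12}\}$ has measure asymptotic to $X/12$, and is a union of $O(\sqrt X)$ intervals. Integrate the inner sum over $x\in B$ and divide by $Y$. Primes within distance $Y$ of an endpoint contribute $O(\sqrt X\,Y\log X)=o(X)$. We obtain
$$\sum_{\substack{\ell\in B\text{ prime}\\ \ell\equiv a\ (12)}}\log\ell\sim\frac X{48}.$$
This is the required equidistribution, and the density is $6/48=1/8$. ∎

**Proof of Theorem 2(b).** It suffices to find a hyperelliptic curve of genus $3$ over $\mathbb F_{p^2}$ whose Frobenius is $p$ or $-p$. Over any extension $\mathbb F_q$ of $\mathbb F_{p^2}$, that curve or its quadratic twist then has $q+1+6\sqrt q$ points.

Suppose $p\ge13$. There are $\lfloor p/12\rfloor\ge1$ supersingular $j$-invariants other than $0$ and $1728$. Let $E/\mathbb F_{p^2}$ have such an invariant. Its Frobenius is $p$ times an automorphism, hence is $\pm p$. So $E[2]$ is rational, and all six solutions of $\gamma^2=-1$ in $\operatorname{End}(E[3])$ are Galois-equivariant.

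A geometric endomorphism $\alpha$ with $\alpha^2+\alpha+2=0$ has degree $2$. It is determined up to sign by its kernel, and the sign is fixed by its trace. So there are at most three such $\alpha$. They come in pairs $\{\alpha,-1-\alpha\}$, so there is at most one pair. Hence $(*)$ fails for at most two of the six choices of $\gamma$. Theorem 4, applied to any other choice, gives the curve.

For $p=7$ and $p=11$ take $y^2=x^7+x$. For $p=7$ it is covered by the Hermitian curve $z^8=x^7+x$, via $y=z^4$. For $p=11$ it is covered by the Hermitian curve $v^{12}=u^{12}+1$, via $(x,y)=(u^2,uv^6)$. In both cases its Frobenius over $\mathbb F_{p^2}$ is therefore $-p$. ∎

## 6. Characteristics 2 and 3, and the proof of Theorem 1

In characteristics $2$ and $3$, biquadratic covers of the line suffice. This idea is due to Nart–Ritzenthaler [NR] and Auer–Top [AT], who obtain sharper results. We include the short argument that we need.

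**Proposition 9.** *Let $p\in\{2,3\}$, and let $t$ be an integer with $|t|<2\sqrt q$, $p\nmid t$ and $8\mid q+1+t$. Then some curve of genus $3$ over $\mathbb F_q$ has $q+1+3t$ points.*

*Proof.* The Jacobian of a $(\mathbb Z/2)^2$-cover of $\mathbb P^1$ is isogenous to the product of the Jacobians of the three intermediate double covers [KR]. So it suffices to find such a cover whose three intermediate curves are all isomorphic to an elliptic curve $E$ with $q+1+t$ points.

*The case $p=3$.* As in Proposition 8, choose $E$ with $q+1+t$ points and rational $2$-torsion. Since $8\mid\#E(\mathbb F_q)$, some point of order $2$ is twice a rational point. Move it to $(0,0)$ in a model $Y^2=X(X+d_1)(X+d_2)$. By $2$-descent $d_1$ is a square, so after scaling
$$E:\ Y^2=X(X+1)(X+d),\qquad d\ne0,1 .$$

For $i\in\mathbb F_3$ put $f_i=(x+i)^2-d$. These polynomials are separable and pairwise coprime. The three curves $y^2=f_if_j$ with $i\ne j$ are the intermediate curves of a $(\mathbb Z/2)^2$-cover, and they are permuted by $x\mapsto x+1$. One of them is
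$$y^2=f_1f_{-1}=x^4-2(1+d)x^2+(1-d)^2 .$$
The substitution $X=2(x^2+y-1-d)$, $Y=2xX$ identifies it with $Y^2=X(X+4)(X+4d)$, which is $E$.

*The case $p=2$.* By (F4) there is an ordinary curve $E:y^2+xy=x^3+bx^2+a^4$, with $a\neq0$, having $q+1+t$ points. Its $2$-primary torsion is cyclic, so it has a rational point of order $8$. The point of order $2$ has $x=0$, and the points of order $4$ have $x=a$. All of these are doubles of rational points.

The $x$-coordinate of a double has the form $\mu^2+\mu+b$, where $\mu$ is the slope of the tangent. Hence $b$ and $a$ have trace $0$ over $\mathbb F_2$. Dividing the equation by $x^2$ gives $z^2+z=x+b+a^4/x^2$. After Artin–Schreier reduction and the substitution $x\mapsto ax$, this becomes
$$E:\ z^2+z=a(x+1/x).$$

Now consider the $(\mathbb Z/2)^2$-cover whose intermediate curves are $z^2+z=r(x)$, for
$$r(x)=ax+\frac ax,\qquad ax+\frac a{x+1},\qquad\frac ax+\frac a{x+1}.$$
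In the coordinates $\xi=x$, $\xi=x+1$ and $\xi=(x+1)/x$ respectively, these functions are
$$a(\xi+1/\xi),\qquad a(\xi+1/\xi)+a,\qquad a(\xi+1/\xi).$$
Since $a$ has trace $0$, all three curves are isomorphic to $E$. ∎

**Proof of Theorem 1.** Hyperelliptic curves of genus $3$ exist over every finite field. Of such a curve and its quadratic twist, one has at least $q+1$ points and the other has at most $q+1$. This proves the theorem with constant $72$ when $m\le24$, and with constant $36$ when $m\le12$.

Let $m\ge25$ and $p\ge5$. The interval $[m-24,m-1]$ contains two solutions of (8) that differ by $12$. At least one of them, say $t$, is prime to $p$. Also
$$4q-t^2\ge m^2-(m-1)^2>28 .$$
Proposition 8 gives a hyperelliptic curve $C^+$ with $q+1+3t\ge q+1+3m-72$ points. Take $C^-$ to be its quadratic twist.

Let $m\ge25$ and $p\in\{2,3\}$. Each of the intervals $[m-16,m-1]$ and $[-m+1,-m+16]$ contains an integer $t$ with $8\mid q+1+t$ and $p\nmid t$. Proposition 9 gives $C^+$ and $C^-$.

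Finally, let $q$ be prime with $m\ge13$, so that $q\ge43$. Choose a solution $t$ of (8) in $[m-12,m-1]$. Then $0<t<q$, so $p\nmid t$. If $q>43$, then
$$4q-t^2\ge4q-(m-1)^2>28 .$$
This is clear for $m\ge15$ and is checked directly for $q=47$ and $q=53$. So Proposition 8 and twisting give the constant $36$.

For $q=43$ we need only a hyperelliptic curve of genus $3$ with at least $47$ points, together with its twist. Such a curve is provided by [BHLR, §4], which gives more than $q+1+4\sqrt q-5$ points for every odd $q<512$. ∎
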